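\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\proofstart}{{\bf Proof\hspace{2em}}}
\newcommand{\proofend}{\hspace*{\fill}\mbox{$\Box$}}
\def\E{\mathbf{E}}
\def\Pr{\mathbf{Pr}}
\def\whp{{\bf whp}}
\def\e{\varepsilon}
\def\cT{{\cal T}}
\def\Tc{T_{\rm cov}}

\begin{document}

\title{Random walks which cannot beat coupon collecting.\\
Sharp cover time bounds without reversibility}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Feige, a simple random walk needs at least $(1-o(1))n\log n$
steps in expectation to visit all vertices of an $n$ vertex graph. The proof
depends on reversibility. We obtain the same bound, with the same constant,
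for two classes of walks which are not reversible.

The first is the non-backtracking walk. On every graph of minimum degree at
least $3$, and from every start vertex, its cover time satisfies
\[
\Tc\ge (1-o(1))\,n\log n
\]
with high probability. No regularity or expansion is assumed.

The second consists of all Markov chains whose largest transition probability
tends to zero, however slowly. This includes the simple random walk on any
digraph whose minimum out-degree tends to infinity.

The constant is best possible in both cases, and neither degree condition can
be relaxed.
\end{abstract}

\section{Introduction}

A simple random walk on a graph or digraph leaves its current vertex along a
uniformly chosen outgoing edge. On an undirected graph, the
{\em non-backtracking walk} makes its first step in this way, and then uses the
following rule:
\begin{quote}
Move to a uniformly chosen neighbour, other than the vertex which was occupied
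at the previous step.
\end{quote}
For any of these walks, let $\Tc$ be the first step by which all $n$ vertices
have been visited. Graphs and digraphs have no loops or parallel edges,
logarithms are natural, and \whp\ means with probability tending to $1$ as
$n\to\infty$.

On the complete graph, covering is coupon collecting and takes about $n\log n$
steps. Aldous \cite{Al} proved that $\E\Tc=\Omega(n\log n)$ for reversible chains
started from stationarity. Feige \cite{Fe} found the sharp form for simple
random walks: $\E\Tc\ge(1-o(1))n\log n$ on every undirected graph, from every
start. No such bound holds for all Markov chains, since a directed cycle is
covered in $n-1$ steps. The question is which non-reversible walks still obey it.

The non-backtracking walk is a natural candidate for an exception. Alon,
Benjamini, Lubetzky and Sodin \cite{ABLS} showed that it can mix faster than the
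simple walk on regular expanders. On random $r$-regular graphs, Cooper and Frieze
\cite{CF1,CF3} showed that forbidding backtracking reduces the cover time from
about $\frac{r-1}{r-2}n\log n$ to about $n\log n$. This leaves open whether a
larger saving on some other graph takes it below $n\log n$.

For digraphs, Cooper and Frieze \cite{CF2} found the cover time of the random
digraph $D_{n,p}$. It is asymptotic to $n\log n$ when $np/\log n\to\infty$.
The closest general result is due to Dubroff and Kahn \cite{DK}, who continued
work of Benjamini, Gurel-Gurevich and Morris \cite{BGM}. They show that for each
constant $C$, a chain whose transition probabilities are small enough in terms
of $C$ is exponentially unlikely to cover its states in $Cn$ steps.

We show that the sharp bound holds in both settings.

\begin{theorem}\label{Th1}
Let $G$ be an $n$ vertex graph of minimum degree at least $3$. For every fixed
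$\e>0$ and every start vertex, the non-backtracking walk on $G$ satisfies
$\Tc\ge(1-\e)n\log n$ \whp.
\end{theorem}

\begin{theorem}\label{Th2}
Let $\delta=\delta(n)\to0$. Consider a Markov chain on $n$ states, all of whose
transition probabilities are at most $\delta$. For every fixed $\e>0$ and every
start state, $\Tc\ge(1-\e)n\log n$ \whp.
\end{theorem}

We add some remarks on these statements and their proofs.
\begin{itemize}
\item[i)] The convergence is uniform over graphs, chains and starting positions.
In particular $\E\Tc\ge(1-o(1))n\log n$ in both cases.

\item[ii)] By Theorem \ref{Th1} and \cite{CF3}, for each fixed $r\ge3$ random
$r$-regular graphs are asymptotically optimal for the non-backtracking walk,
among all graphs of minimum degree at least $3$.

\item[iii)] Theorem \ref{Th2} gives a directed version of Feige's theorem.
\begin{corollary}\label{dig}
The simple random walk on an $n$ vertex digraph of minimum out-degree
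$d(n)\to\infty$ satisfies $\Tc\ge(1-o(1))n\log n$ \whp.
\end{corollary}
Section \ref{disc} shows that this is false for every fixed $d$.

\item[iv)] Theorem \ref{Th2} reaches the optimal time, whereas \cite{DK} treats
linear times. Our bound on the probability of covering is weaker than theirs.

\item[v)] Both proofs cut the walk into blocks and condition on their end states.
The blocks are then independent, and it suffices to find many vertices which
they have a reasonable chance of missing. For Theorem \ref{Th1} we find these by
running the walk backwards. For Theorem \ref{Th2} we use a random spanning tree.
\end{itemize}

\subsection{Random walk properties}\label{RWP}

Let $(X_t)$ be a Markov chain with transition matrix $P$ on a set $\Omega$ of at
most $n^2$ states, with $X_0$ fixed. Suppose $\Omega$ is partitioned into
nonempty sets $D_v$, $v\in V$, where $|V|=n$. The chain {\em visits} $v$ at step
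$t$ if $X_t\in D_v$. We write $\|\cdot\|$ for the $\ell_1$ norm.

Fix $0<\e<1/10$, let $n$ be large, and put
\[
s=(1-6\e)\log n,\quad L=n^{\e/2},\quad q=1-\frac1L,\quad
J_0=\lceil\sqrt n\,\rceil,\quad J=J_0\left\lfloor\frac{sn}{J_0L}\right\rfloor .
\]
Thus $JL\le sn$ and $JL\sim sn$. Let $\zeta_1,\dots,\zeta_J$ be independent of
each other and of the chain, with $\Pr(\zeta_j=t)=(1-q)q^t$ for $t\ge0$. Cut the
walk into consecutive {\em blocks} of $\zeta_1,\dots,\zeta_J$ steps. Block $j$
runs from a state $Y_{j-1}$ to a state $Y_j$, both included. By Chebyshev's
inequality, $\sum_j\zeta_j\ge(1-7\e)n\log n$ \whp. As $\e$ is arbitrary, each
theorem follows once we show that \whp\ some $v$ is missed by all $J$ blocks.

A block is a walk which is killed with probability $1-q$ before each step.
Started at $a$, it ends at $y$ with probability $R(a,y)$, where
\begin{equation}\label{R}
R=(1-q)\sum_{t\ge0}q^tP^t=(1-q)I+qPR=(1-q)I+qRP .
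\end{equation}
The expected number of times it is at $y$ is $LR(a,y)$. Let $h_v(a)$ be the
probability that it visits $v$, and let $\phi_v(a,y)$ be the same probability
conditioned on ending at $y$. Put $\phi_v(a,y)=0$ if $R(a,y)=0$.

\paragraph{Unvisited Vertices}

Given $Y=(Y_0,\dots,Y_J)$, the blocks are independent. The conditional
probability that they all miss $v$ is therefore $e^{-W_v}$, where
\[
p_j(v)=\phi_v(Y_{j-1},Y_j),\qquad W_v=-\sum_{j=1}^J\log(1-p_j(v)).
\]

\begin{lemma}\label{second}
Let $U=\{v:W_v\le(1-\e)\log n\}$. The probability that $|U|\ge n^{1-\e/8}$ and
the blocks visit every $v\in V$ is $o(1)$.
\end{lemma}

\proofstart
Condition on $Y$. Let $p_j(v,w)$ be the probability that block $j$ visits both
$v$ and $w$, and put
\[
A_{vw}=4\sum_j\bigl(p_j(v,w)+p_j(v)p_j(w)\bigr).
\]
Let $Z$ be the sum of $e^{W_v}$ over the unvisited $v\in U$. It has mean $|U|$
and variance $\sum_{v,w\in U}(r_{vw}-1)$, where
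\[
r_{vw}=\prod_j\frac{1-p_j(v)-p_j(w)+p_j(v,w)}{(1-p_j(v))(1-p_j(w))}.
\]
Always $r_{vw}\le e^{W_v}\le n^{1-\e}$. Suppose $A_{vw}\le1$, so that
$p_j(v),p_j(w)$ do not both exceed $1/2$. If neither does, the $j$th factor is at
most $1+4p_j(v,w)$. If, say, $p_j(v)\le1/2<p_j(w)$, it is at most
$1/(1-p_j(v))\le1+4p_j(v)p_j(w)$. Thus $r_{vw}\le e^{A_{vw}}\le1+2A_{vw}$.
In all cases, $r_{vw}-1\le2n^{1-\e}A_{vw}$.

Block $j$ visits at most $\zeta_j+1$ vertices, and $\E(\zeta_j+1)^2\le2L^2$.
Averaging over $Y$, we get $\E\sum_{v,w}A_{vw}\le16JL^2\le16Ln\log n$. By
Chebyshev's inequality, the probability in the lemma is at most
\[
\frac{2n^{1-\e}\cdot16Ln\log n}{n^{2-\e/4}}=32\,n^{-\e/4}\log n .
\]
\proofend

\paragraph{The End State of a Block}

A typical step has little influence on where its block ends. Define
\[
\Delta(a,b)=\|R(a,\cdot)-R(b,\cdot)\|,\qquad
\rho(a)=\sum_bP(a,b)\Delta(a,b),\qquad \beta=3\sqrt{(\log n)/L}.
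\]
Part (a) below is an entropy estimate of the kind used by Benjamini,
Duminil-Copin, Kozma and Yadin \cite{BDKY}. We write $H$ for Shannon entropy.
Pinsker's inequality \cite{CT} says that the relative entropy of two
distributions is at least half the square of their $\ell_1$ distance.

\begin{lemma}\label{end}
{\rm (a)} For every $x\in\Omega$, $\ \sum_aR(x,a)\rho(a)\le\beta$.

{\rm (b)} For every $a\in\Omega$ and $b\in D_v$,
\[
\sum_yR(b,y)\,|\phi_v(a,y)-h_v(a)|\le2\max_{b'\in D_v}\Delta(a,b').
\]
\end{lemma}

\proofstart
(a) Let $f(a)=H(R(a,\cdot))\in[0,2\log n]$. By \eqref{R}, $R(a,\cdot)$ is a
mixture of a point mass and the distributions $R(b,\cdot)$. The entropy of a
mixture exceeds the mean entropy of its components by their mean relative entropy
with respect to the mixture. Hence
\[
f(a)-q(Pf)(a)\ge\frac q2\sum_bP(a,b)\Delta(a,b)^2\ge\frac14\rho(a)^2 .
\]
Multiply by $R(x,a)$ and sum over $a$. By \eqref{R} the left side becomes
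$f(x)/L$. Now apply the Cauchy--Schwarz inequality.

(b) Let $k(b')$ be the probability that a block from $a$ first enters $D_v$ at
$b'$. Then $\sum_{b'}k(b')=h_v(a)$, and by the Markov property
\[
R(a,y)\bigl(\phi_v(a,y)-h_v(a)\bigr)=\sum_{b'\in D_v}k(b')\bigl(R(b',y)-R(a,y)\bigr).
\]
Thus $\sum_yR(a,y)|\phi_v(a,y)-h_v(a)|\le\max_{b'}\Delta(a,b')$. Replacing the
weights $R(a,y)$ by $R(b,y)$ adds at most $\Delta(a,b)$.
\proofend

Suppose a block $a_0,a_1,\dots$ ends at $y$, and first visits $v$ at its step
$t$. Put
\[
\Phi_v=\min_{0\le i\le t}\phi_v(a_i,y).
\]
Let $\Lambda=3\log n$, and let $\psi(\theta)=\min\{1/(1-\theta),\Lambda\}$ for
$0\le\theta\le1$. The function $\psi$ is nondecreasing and has Lipschitz
constant $\Lambda^2$.

\begin{lemma}\label{min}
Consider a block from $x$, conditioned to end at $y$, and let $p=\phi_v(x,y)$.
For $0\le\theta<1$,
\begin{equation}\label{min1}
\Pr(v\text{ is visited and }\Phi_v>\theta)\ge\frac{p-\theta}{1-\theta}.
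\end{equation}
Moreover,
\begin{equation}\label{min2}
\min\{-\log(1-p),\,\log n\}\le\E[\psi(\Phi_v);\ v\text{ is visited}].
\end{equation}
\end{lemma}

\proofstart
Let $r$ be the probability that the block reaches a state $a$ with
$\phi_v(a,y)\le\theta$ while $v$ is still unvisited. Stop at the first such
state. By the Markov property, $1-p\ge(1-\theta)r$, and the probability that $v$
is visited with $\Phi_v\le\theta$ is at most $\theta r$. The left side of
\eqref{min1} is therefore at least $p-\theta(1-p)/(1-\theta)$, as required.

Let $p'=\min\{p,1-1/\Lambda\}$. By \eqref{min1}, the right side of \eqref{min2}
is at least
\[
p'+\int_0^{p'}\frac{p'-\theta}{(1-\theta)^3}\,d\theta=p'+\frac{p'^2}{2(1-p')}.
\]
If $p'=p$, this is at least $-\log(1-p)$, by comparing power series. Otherwise it
equals $(\Lambda-1/\Lambda)/2$, which is at least $\log n$.
\proofend

\section{Proof of main results}

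\subsection{Properties of the non-backtracking walk}

Let $\Omega$ be the set of {\em arcs} $(w,u)$ of $G$, two for each edge, and let
$D_v$ be the set of $d(v)$ arcs pointing to $v$. The chain moves from $(w,u)$ to
each $(u,w')$ with $w'\ne w$ with probability $1/(d(u)-1)$. A walk started at a
vertex $u$ corresponds to a uniform choice of $X_0\in D_u$, so it suffices to
treat each fixed $X_0$. Write $\bar a$ for the reverse of the arc $a$.

\begin{observation}\label{rev}
$P(a,b)=P(\bar b,\bar a)$ for all arcs $a,b$. In particular, $P$ is doubly
stochastic.
\end{observation}

The next lemma is our substitute for reversibility. At most points of an
excursion from $v$, turning round hardly changes the chance of returning.

\begin{lemma}\label{turn}
Let $Z_0,\dots,Z_t$ be a block started from a uniformly chosen arc leaving $v$.
Then
\[
\sum_{i\ge0}\E\Bigl[\bigl(h_v(Z_i)-h_v(\bar Z_i)\bigr)^2;\ t\ge i,\
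Z_0,\dots,Z_i\notin D_v\Bigr]\le9 .
\]
\end{lemma}

\proofstart
Write $h=h_v$. We have $h=1$ on $D_v$, and $Ph=h/q\ge h$ elsewhere. Since $P$ is
doubly stochastic,
\[
\sum_{a\notin D_v}\sum_bP(a,b)(h(a)-h(b))^2
\le\sum_{a\notin D_v}\bigl(P(h^2)(a)-h(a)^2\bigr)\le\sum_{a\in D_v}h(a)^2=d(v).
\]
Let $u\ne v$, and let $w,w',w''$ be distinct neighbours of $u$. Then
\[
h(w,u)-h(u,w)=[h(w,u)-h(u,w')]-[h(w'',u)-h(u,w')]+[h(w'',u)-h(u,w)],
\]
and each bracket is the difference across a permitted transition at $u$. Square
this identity, average over $w',w''$, and sum over $w$ and $u$. We obtain
\begin{equation}\label{energy}
\sum_{a\notin D_v}(h(a)-h(\bar a))^2\le9\,d(v).
\end{equation}
Fix $a\notin D_v$. Reversing a path which starts with an arc leaving $v$, avoids
$D_v$ and ends at $a$, gives a path from $\bar a$ stopped on first entering
$D_v$. By Observation \ref{rev}, the probabilities of these paths sum to at most
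$1$. Hence
\[
\sum_i\Pr(t\ge i,\ Z_i=a,\ Z_0,\dots,Z_i\notin D_v)\le1/d(v).
\]
The lemma follows from \eqref{energy}.
\proofend

The walk may be far from stationary. However, its time-averaged distribution is
nearly constant locally. Let $\nu$ be the average of the distributions of
$Y_0,\dots,Y_{J_0-1}$, and let $\mu=\nu R$. For $a\in D_v$ define
\[
m(a)=\frac{\nu(D_v)}{d(v)},\qquad \Delta^*(a)=\max_{b,b'\in D_v}\Delta(b,b').
\]

\begin{lemma}\label{flat}
Let $\kappa=\sum_{a,b}P(a,b)|\nu(a)-\nu(b)|$. Then
\[
\kappa=O(n^{-1/4}\log n),\qquad \|\nu-m\|\le4\kappa,\qquad
\sum_a\mu(a)\Delta^*(a)=O(\beta).
\]
\end{lemma}

\proofstart
By telescoping, $\|\nu-\mu\|\le2/J_0$. From \eqref{R},
$q(\mu-\mu P)=(1-q)(\nu-\mu)$, and so $\|\nu-\nu P\|\le6/J_0$. The entropies of
two distributions on $\Omega$ at $\ell_1$ distance $\theta\le1/2$ differ by at
most $\theta\log(|\Omega|/\theta)$, see \cite{CT}. Thus
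$H(\nu P)-H(\nu)=O(n^{-1/2}\log n)$. This difference is the relative entropy of
the distribution $\nu(a)P(a,b)$ on pairs, with respect to the distribution
$(\nu P)(b)P(a,b)$. Pinsker's inequality, and the bound on $\|\nu-\nu P\|$, give
the estimate for $\kappa$.

Let $\kappa(a)=\sum_bP(a,b)|\nu(a)-\nu(b)|$. Distinct arcs $a,a'\in D_v$ have
$d(v)-2$ common successors. Averaging the triangle inequality over these,
\[
|\nu(a)-\nu(a')|\le\frac{d(v)-1}{d(v)-2}\bigl(\kappa(a)+\kappa(a')\bigr)
\le2\bigl(\kappa(a)+\kappa(a')\bigr).
\]
Average over $a'$ and sum over $a$ to get $\|\nu-m\|\le4\kappa$.

Finally, let $w,w',w''$ be distinct neighbours of $v$. By \eqref{R} and the
triangle inequality,
\[
\Delta\bigl((w,v),(w',v)\bigr)\le\frac2L+\frac{\Delta\bigl((v,w),(v,w')\bigr)}{d(v)-1}
\le\frac2L+\rho(w'',v).
\]
Average over $w''$. As $d(v)/(d(v)-2)\le3$, this gives
$\sum_am(a)\Delta^*(a)\le2/L+3\sum_am(a)\rho(a)$. Both $\Delta^*$ and $\rho$ are
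at most $2$, and $\|m-\mu\|\le4\kappa+2/J_0=O(\beta)$. We can therefore replace
$m$ by $\mu$ on both sides, and use Lemma \ref{end}(a).
\proofend

\subsection{Cover time of the non-backtracking walk}

Define
\[
\xi_j=\sum_v\min\{-\log(1-p_j(v)),\,\log n\}.
\]

\begin{lemma}\label{budget}
Uniformly in $X_0$, $\ \E(\xi_1+\dots+\xi_{J_0})\le(1+o(1))J_0L$.
\end{lemma}

\proofstart
Define two distributions on finite paths $a_0,\dots,a_t$ by
\[
\Pi=\nu(a_0)\,(1-q)q^t\prod_{i<t}P(a_i,a_{i+1}),\qquad
\Pi'=m(a_t)\,(1-q)q^t\prod_{i<t}P(a_i,a_{i+1}).
\]
Bound $|\nu(a_0)-m(a_t)|$ by the triangle inequality along the path. Double
stochasticity and Lemma \ref{flat} give
\begin{equation}\label{PiPi}
\|\Pi-\Pi'\|\le\sum_t(1-q)q^t(t+4)\kappa=O(n^{-1/5}\log n).
\end{equation}

Given a path, let $v$ be the vertex with $a_t\in D_v$, and let $F$ be the event
that $a_0,\dots,a_{t-1}\notin D_v$. Among the first $J_0$ blocks, the expected
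number which begin with this path is $J_0L$ times its $\Pi$-probability. The end
state $y$ of such a block has distribution $R(a_t,\cdot)$. Sampling $y$ in this
way, we have from \eqref{min2} that
\[
\E(\xi_1+\dots+\xi_{J_0})\le J_0L\ \E_\Pi[\psi(\Phi_v);F].
\]
It remains to show that the last expectation is at most $1+o(1)$.

Let $M=\lceil\log^5n\rceil$. Paths with $t\le M$ contribute at most
$\Lambda(M+1)/L=o(1)$. If $t>M$ and $1\le i\le M$, then
\[
\psi(\Phi_v)\le\psi(h_v(a_{t-i}))+\Lambda^2\,|\phi_v(a_{t-i},y)-h_v(a_{t-i})| .
\]
By Lemma \ref{end}(b), the mean over $y$ of the absolute value is at most
\[
2\Delta^*(a_t)+2\sum_{k=1}^i\Delta(a_{t-k},a_{t-k+1}).
\]
Under $\Pi$, the arc $a_t$ has distribution $\mu$. Also, the probability that
$t\ge k$ and $(a_{t-k},a_{t-k+1})=(a,b)$ is $q^k\mu(a)P(a,b)$. By Lemmas
\ref{end}(a) and \ref{flat}, the error term thus has expectation
$O(\Lambda^2M\beta)=o(1)$. Average over $i$ and use \eqref{PiPi} to get
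\begin{equation}\label{avg}
\E_\Pi[\psi(\Phi_v);F]\le
\frac1M\sum_{i=1}^M\E_{\Pi'}[\psi(h_v(a_{t-i}));\ F,\ t>M]+o(1).
\end{equation}

Now condition on $v$, and put $Z_i=\bar a_{t-i}$. By Observation \ref{rev}, under
$\Pi'$ the path $Z_0,\dots,Z_t$ is a block started from a uniform arc leaving
$v$. The event $F$ says that $Z_0,\dots,Z_{t-1}\notin D_v$. By Lemma \ref{turn}
and the Cauchy--Schwarz inequality, replacing $h_v(a_{t-i})=h_v(\bar Z_i)$ by
$h_v(Z_i)$ changes the right side of \eqref{avg} by at most
$3\Lambda^2/\sqrt M=o(1)$.

Given that $t\ge i$, and given $Z_0,\dots,Z_i$, the probability of $F$ is at most
$1-qh_v(Z_i)$. Indeed, $F$ fails if the block goes on to visit $v$ and then
survives one more step. Since $(1-qh)\psi(h)\le1+\Lambda/L$ for all $h\in[0,1]$,
each of the $M$ resulting expectations is at most $1+\Lambda/L$.
\proofend

\medskip
{\em Proof of Theorem \ref{Th1}.}
Split the blocks into $J/J_0$ consecutive groups of size $J_0$. By the Markov
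property, Lemma \ref{budget} bounds the expected sum of the $\xi_j$ in each
group, conditional on the end states of the earlier groups. As
$\min\{-\log(1-p),\log n\}\le2p\log n$, we have
$\xi_j\le2\log n\cdot\E(\zeta_j+1\mid Y)$. The sum in one group therefore has
second moment at most $8J_0^2L^2\log^2n$.

The deviations of the group sums from their conditional means are martingale
differences. Their total variance is at most $8JJ_0L^2\log^2n=o(n^2)$. Thus \whp
\[
\sum_v\min\{W_v,\log n\}\le\sum_j\xi_j\le(1-5\e)n\log n .
\]
When this holds, at least $\e n$ vertices have $W_v\le(1-\e)\log n$. By Lemma
\ref{second}, \whp\ some vertex is unvisited.
\proofend

\subsection{Properties of walks with small transition probabilities}\label{trees}

A general chain may have vertices which it cannot avoid once it comes near them.
We limit their number by counting in a random spanning tree.

Let $Q$ be a nonnegative matrix on a finite set $S$, $|S|\ge2$. Assume that its
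diagonal is zero, its entries are at most $\delta\le1/2$, and its row sums are
less than $1$. The {\em $Q$-walk} moves according to $Q$, and goes to an
absorbing state $\partial$ with the remaining probability $Q(u,\partial)$. Let
$h_v(u)$ be its probability of reaching $v$ from $u$. Let $g(v)=(I-Q)^{-1}(v,v)$
be the expected number of visits to $v$ starting from $v$, and let
\[
\sigma(v)=\min_{u\in S\setminus\{v\}}(1-h_v(u)).
\]

Let each $u\in S$ choose a {\em parent} in $S\cup\{\partial\}$ independently
according to $Q(u,\cdot)$, and condition on there being no cycle. This gives a
random tree $\cT$ rooted at $\partial$. Let $\cT_u$ consist of $u$ and its
descendants, and let $w_u=1-\sum_{z\in\cT_u}Q(u,z)$. If $v$ is made a second
root, with no parent, the same construction gives a random forest. We denote its
distribution by $\Pr^v$.

We use Wilson's theorem \cite{Wi}, which says that the tree or forest can be
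generated as follows. Start with the roots, and take the vertices in any order.
From each, run the $Q$-walk until it meets the part already built, and add the
loop erasure of its path.

\begin{observation}\label{compare}
If an event $A$ is determined by the parents of the vertices other than $v$, then
$\Pr(A)\le g(v)\Pr^v(A)$. Also $\Pr(w_v\le\alpha)\le\alpha g(v)$ for $\alpha>0$.
\end{observation}

\proofstart
By the matrix-tree theorem, the normalising constants of the tree and the forest
are $\det(I-Q)$ and its principal minor with $v$ deleted. By Cramer's rule the
second is $g(v)$ times the first. A forest extends to a tree by giving $v$ any
parent outside $\cT_v$. Hence $\Pr(A)=g(v)\,\E^v[w_v;A]$, which implies both
claims.
\proofend

The next lemma gives the sharp constant. It shows that if $g$ is mostly bounded
and $\delta$ is small, then $\sigma(v)$ is mostly at least about $1/g(v)$.

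\begin{lemma}\label{sharp}
There are numbers $\lambda(v)\in[0,1]$ such that
$\sigma(v)\ge(1-\lambda(v))/g(v)$ for all $v$, and
\[
\sum_v\lambda(v)\le15\sum_v\min\{1,\delta^{1/4}g(v)\}.
\]
\end{lemma}

\proofstart
Let $\lambda(v)=\max_{x\ne v}\Pr(x\in\cT_v)$. By Observation \ref{compare} and
Wilson's theorem, $\Pr(x\notin\cT_v)\le g(v)(1-h_v(x))$. This is the first claim.

Put $\alpha=\delta^{1/4}$ and $\ell=\delta^{-1/2}/2$. Conditional on $\cT_u=A$,
the following are independent: the parents of the vertices of $A\setminus\{u\}$,
the parent of $u$, and the tree on the complement of $A$. The parent of $u$ has
distribution $\omega=Q(u,\cdot)/w_u$ on the complement of $A$. For
$v\in S\setminus A$, let
\[
f_v(u,A)=\Pr(u\in\cT_v\mid\cT_u=A).
\]
Call $u$ {\em special} if $|\cT_u|\ge\ell$, $w_u>\alpha$, and the parent $v$ of
$u$ lies in $S$ and satisfies $f_v(u,\cT_u)\ge\alpha$.

Fix $v$, choose $x$ attaining $\lambda(v)$, and follow the tree path
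$x=u_0,u_1,\dots$ towards $\partial$. Suppose $x\in\cT_v$, and let $u$ be the
child of $v$ on this path. Two cases are unlikely.
\begin{enumerate}
\item $f_v(u,\cT_u)<\alpha$. Stop at the first $u_i$ with $v\notin\cT_{u_i}$ and
$f_v(u_i,\cT_{u_i})<\alpha$. Given $\cT_z=A$, whether we stop at $z$ depends only
on the parents of $A\setminus\{z\}$. After stopping, the path therefore reaches
$v$ with probability less than $\alpha$. So this case has probability at most
$\alpha$.
\item $|\cT_u|<\ell$ and $w_u>\alpha$. Then $u=u_i$ with $i+1<\ell$. For each
$i$, condition on $u_i$ and $\cT_{u_i}$. If $w_{u_i}>\alpha$, the next vertex is
$v$ with probability at most $\delta/\alpha$. So this case has probability at
most $\ell\delta/\alpha\le\alpha$.
\end{enumerate}
In all other cases, $w_u\le\alpha$ or $u$ is special. Each $u$ has only one
parent, so summing over $v$ and using Observation \ref{compare} gives
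\begin{equation}\label{lam}
\sum_v\lambda(v)\le2\alpha|S|+\sum_u\min\{1,\alpha g(u)\}+\E\,|\{u:u\text{ is special}\}| .
\end{equation}

Condition on $\cT_u=A$, where $|A|\ge\ell$ and $w_u>\alpha$. For
$v\in S\setminus A$, the set $\cT_v\setminus A$ is determined by the tree outside
$A$, and $f_v(u,A)=\E\,\omega(\cT_v\setminus A)$. If $f_v(u,A)\ge\alpha$, then
with probability at least $\alpha/2$ we have
$\omega(\cT_v\setminus A)\ge\alpha/2$. This implies
$|\cT_v\setminus A|\ge\alpha^2/(2\delta)=\ell$.

Call $u$ a {\em fork} if its parent $v$ lies in $S$, and both $\cT_u$ and
$\cT_v\setminus\cT_u$ have size at least $\ell$. As the parent of $u$ is
independent of the tree outside $A$, we have shown that
\[
\Pr(u\text{ is special})\le(2/\alpha)\Pr(u\text{ is a fork}).
\]

Any tree has at most $3|S|/\ell$ forks. To see this, call $z\in S$ large if
$|\cT_z|\ge\ell$. The large vertices form a forest with at most $|S|/\ell$
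leaves, so at most $2|S|/\ell$ of them have a large sibling. For the other forks
the sets $\cT_v\setminus\cT_u$ are disjoint, so there are at most $|S|/\ell$ of
them. The last term of \eqref{lam} is thus at most
$6|S|/(\alpha\ell)=12\alpha|S|$. Since $g\ge1$, the lemma follows.
\proofend

When $g$ is mostly large, a cruder estimate will be enough.

\begin{lemma}\label{crude}
For every integer $k\ge2$,
\[
|\{v:g(v)\le k/2\}|\le6k^3\,\Sigma,\qquad\text{where}\quad
\Sigma=\sum_v\min\{1,g(v)\sqrt{\sigma(v)}\}.
\]
\end{lemma}

\proofstart
Independently of $\cT$, give each $u$ a {\em spare} $b(u)$ with distribution
$Q(u,\cdot)$. Choose $x(v)\ne v$ attaining $\sigma(v)$. Let $E_v$ be the event
that $x(v)\in\cT_v$, and that the child $u$ of $v$ on the path from $x(v)$ has
$b(u)\in\cT_v$.

To estimate $\Pr^v(E_v)$, run the first walk of Wilson's algorithm from $x(v)$,
and write $\sigma=\sigma(v)$. This walk misses $v$ with probability $\sigma$. By
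the Markov property, the probability that it meets a vertex $z$ with
$1-h_v(z)>\sqrt\sigma$ before reaching $v$ is at most $\sqrt\sigma$. If neither
happens, let $u$ be its last vertex before $v$, and run the second walk from
$b(u)$. Then $b(u)\notin\cT_v$ with probability at most
$1-h_v(u)\le\sqrt\sigma$. By Observation \ref{compare}, $E_v$ fails in $\cT$ with
probability at most $3g(v)\sqrt\sigma$. Hence the number $D$ of failing events
$E_v$ satisfies $\E D\le3\Sigma$.

Call $u$ {\em sound} if it is the only child of a vertex $v\in S$, and
$b(u)\in\cT_v$. The events $E_v$ which hold select $|S|-D$ distinct children, and
leave $D$ vertices unselected. A selected child is unsound only if it has an
unselected sibling. Thus at most $2D$ vertices are unsound.

Let $\Gamma=(v_0,v_1,\dots,\partial)$ be the tree path from $v_0=v$. Let $B_v$ be
the event that some $v_j\in S$ with $j<k$ is unsound. If $v_j$ is the first
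unsound vertex, then $v_0,\dots,v_{j-1}$ are only children, so $v$ is determined
by $v_j$ and $j$. Therefore $\sum_v\Pr(B_v)\le6k\Sigma$. It now suffices to show
that $\Pr(B_v)\le1/k^2$ implies $g(v)>k/2$.

Fix a value of $\Gamma$ with $\Pr(B_v\mid\Gamma)\le1/k^2$. A child of $\partial$
is unsound, so $v_0,\dots,v_k\in S$. For $j<k$, run the $Q$-walk from $v_j$ until
it next meets $\Gamma$. By Wilson's theorem, the meeting point is distributed as
the first vertex of $\Gamma$ on the tree path from $b(v_j)$, given $\Gamma$.
Outside $B_v$ we have
\[
b(v_j)\in\cT_{v_{j+1}}=\cT_{v_0}\cup\{v_1,\dots,v_{j+1}\},\qquad b(v_j)\ne v_j .
\]
So either $b(v_j)=v_{j+1}$, which has probability at most $1/2$, or the meeting
point is $v_i$ for some $i\le\max\{j-1,0\}$.

Let $F(j)=\max_{i\le j}(1-h_v(v_i))$. Then $F$ is nondecreasing, $F(0)=0$, and
we have shown that
\[
F(j)\le\tfrac12F(j-1)+\tfrac12F(j+1)+1/k^2\qquad(1\le j<k).
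\]
Successive increments of $F$ thus decrease by at most $2/k^2$. Hence
$1\ge F(k)\ge kF(1)-1$, that is, $F(1)\le2/k$. Taking $j=0$, the probability
$1/g(v)$ that the walk from $v$ never returns is at most $F(1)/2+1/k^2<2/k$.
\proofend

\subsection{Cover time of walks with small transition probabilities}

We now take $\Omega=V$ and $D_v=\{v\}$ in Section \ref{RWP}. Deleting the steps
at which the chain stays put does not increase $\Tc$, and leaves all transition
probabilities at most $\delta/(1-\delta)$. We may therefore assume that $P$ has
zero diagonal and that $\delta\le1/2$. Let $g$ and $\sigma$ be as in Section
\ref{trees}, for $Q=qP$. The two definitions of $h_v$ then agree. Put
\[
N_v=\sum_{j=1}^Jh_v(Y_{j-1}),\qquad n(K)=|\{v:N_v\le s/K\}| .
\]
For every $x$ we have $h_v(x)g(v)=LR(x,v)$ and $h_v(x)\ge h_u(x)h_v(u)$. Hence
\begin{equation}\label{N}
\sum_vN_v\,g(v)\le sn,\qquad N_v\ge N_u\,h_v(u).
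\end{equation}
For $0<z<1$ let $c(z)=\log(1/z)/(1-z)$. Then $c(z)\le1/z$ and
$c(z)\le1+\log(1/z)$. By convexity, $-\log(1-p)\le p\,c(z)$ for $0\le p\le1-z$.
Write
\[
c_v=c((1-\e)\sigma(v)),\qquad \eta=\exp\bigl(-(\log n)^{1/4}\bigr).
\]

\begin{lemma}\label{WN}
The following holds \whp. All but at most $\eta n$ of the vertices $v$ with
$\sigma(v)\ge\eta$ satisfy
\[
W_v\le\bigl((1+\e)N_v+\sqrt{\log n}\,\bigr)\,c_v .
\]
\end{lemma}

\proofstart
Call $(j,v)$ {\em bad} if $\sigma(v)\ge\eta$ and $p_j(v)>1-(1-\e)\sigma(v)$. For
a bad pair, apply \eqref{min1} with $\theta=1-(1-\e/2)\sigma(v)$. Given $Y$, with
probability at least $\e/2$ block $j$ visits $v$ and has $\Phi_v>\theta$. In that
event, either the block starts at $v$, or it makes a step from some $u$ to $v$
with
\[
\phi_v(u,Y_j)-h_v(u)\ge\e\eta/2 .
\]
By Lemma \ref{end}, the sum of $|\phi_v(u,Y_j)-h_v(u)|$ over all steps $(u,v)$ of
a block has expectation at most $2L\beta$. The expected number of bad pairs is
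therefore at most
\[
\frac{2J}{\e}\left(1+\frac{4L\beta}{\e\eta}\right)=n^{1-\e/4+o(1)}=o(\eta n).
\]
If $\sigma(v)\ge\eta$ and $v$ is in no bad pair, then $W_v\le c_v\sum_jp_j(v)$.

Given $Y_0,\dots,Y_{j-1}$, the variable $p_j(v)\in[0,1]$ has mean
$h_v(Y_{j-1})$. Since $(1+\e)^p\le1+\e p$ on $[0,1]$, it follows that
\[
\E\Bigl[(1+\e)^{\sum_jp_j(v)}\,e^{-\e N_v}\Bigr]\le1 .
\]
As $(1+\e)\log(1+\e)\ge\e$, the probability that
$\sum_jp_j(v)>(1+\e)N_v+\sqrt{\log n}$ is at most
$(1+\e)^{-\sqrt{\log n}}=o(\eta)$. Apply Markov's inequality to the number of
exceptional vertices.
\proofend

The last lemma is deterministic. It uses nothing about the numbers $N_v$ except
\eqref{N} and the stated hypothesis.

\begin{lemma}\label{many}
Suppose that $n(K)<n/\sqrt K$ for every power of two $K\ge\log^4n$. There is an
absolute constant $B$ such that, for large $n$, at least $n/\log^Bn$ vertices
satisfy
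\[
\sigma(v)\ge\frac1{\log^Bn}\qquad\text{and}\qquad N_vc_v\le\frac{1+\e}{(1-\e)^2}\,s .
\]
\end{lemma}

\proofstart
Let $K_0=2^{66}$. In Case 1, some power of two $K\ge K_0$ has
$n(K)\ge n/\sqrt K$. We take the largest such $K$, so that $K<\log^4n$. In Case 2
there is none, and we put $K=K_0$.

Let $M>K$ be a power of two. By \eqref{N}, at most $n/M$ vertices have both
$N_v>s/M$ and $g(v)>M^2$. So in either case
\begin{equation}\label{tail}
|\{v:g(v)>M^2\}|\le n(M)+n/M\le2n/\sqrt M .
\end{equation}

{\em Case 1.} Let $\theta=1/(2K^7)$. The intervals $((1-\theta)\tau,\tau]$, for
$\tau=(1+i/K^7)s/K$ and $1\le i\le K^7$, are disjoint. Choose one which contains
$N_v$ for at most $n/K^7$ vertices, and let $S=\{v:N_v\le\tau\}$. Define $g_S$
and $\sigma_S$ from the restriction of $qP$ to $S$. Clearly $g_S\le g$.

By \eqref{tail} with $M=16K$, at least $n/(2\sqrt K)$ vertices of $S$ have
$g_S(v)\le256K^2$. Lemma \ref{crude} with $k=512K^2$ gives
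\[
\sum_{v\in S}\min\{1,g_S(v)\sqrt{\sigma_S(v)}\}\ge
\frac{n}{12\cdot2^{27}K^{13/2}}\ge\frac{4n}{K^7}.
\]
From this sum we remove three kinds of term. Those with $g(v)>K^{28}$ contribute
at most $2n/K^7$, by \eqref{tail}. Those with $N_v>(1-\theta)\tau$ contribute at
most $n/K^7$. Those of size less than $1/(2K^7)$ contribute at most $n/(2K^7)$.
At least $n/(2K^7)$ vertices remain, and they satisfy
\[
N_v\le(1-\theta)\tau,\qquad \sigma_S(v)\ge1/(4K^{70}).
\]

Let $v$ be one of them. If $u\notin S$, then $h_v(u)\le N_v/N_u\le1-\theta$ by
\eqref{N}. A block from $u\in S\setminus\{v\}$ is killed or leaves $S$ before
reaching $v$ with probability at least $\sigma_S(v)$. Hence
$\sigma(v)\ge\theta\sigma_S(v)\ge1/(8K^{77})$, and
\[
N_vc_v\le\frac{2s}{K}\bigl(1+\log(16K^{77})\bigr)\le s .
\]
As $K<\log^4n$, this completes Case 1.

{\em Case 2.} By \eqref{tail}, for every fixed power of two $M>K_0$,
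\[
\sum_v\min\{1,\delta^{1/4}g(v)\}\le\bigl(\delta^{1/4}M^2+2/\sqrt M\bigr)n .
\]
Since $\delta\to0$ and $M$ is arbitrary, this sum is $o(n)$. By Lemma
\ref{sharp}, all but $o(n)$ vertices have $\sigma(v)\ge(1-\e)/g(v)$. By
\eqref{tail}, all but $o(n)$ have $g(v)\le\log n$. By \eqref{N}, at least
$\e n/2$ have $N_vg(v)\le(1+\e)s$. Thus at least $\e n/4$ vertices have all three
properties. For these, $\sigma(v)\ge(1-\e)/\log n$ and $c_v\le g(v)/(1-\e)^2$,
which gives the result.
\proofend

\medskip
{\em Proof of Theorem \ref{Th2}.}
For $z>0$, count the blocks $j$ which visit $v$ and satisfy
$\sum_{i\le j}h_v(Y_{i-1})\le z$. The second condition is known when the block
starts, so the count has expectation at most $z$. Hence
$\Pr(v\text{ is visited and }N_v\le z)\le z$. By Markov's inequality, the
probability that all vertices are visited and $n(K)\ge n/\sqrt K$ is at most
$s/\sqrt K$. Summed over the powers of two $K\ge\log^4n$, this is $O(1/\log n)$.

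So \whp\ either some vertex is unvisited, or the conclusions of Lemmas \ref{WN}
and \ref{many} both hold. In the second case, as $\eta=o(\log^{-B}n)$, at least
$n/(2\log^Bn)$ vertices satisfy
\[
W_v\le\frac{(1+\e)^2}{(1-\e)^2}\,s+O\bigl(\sqrt{\log n}\,\log\log n\bigr)
\le(1-\e)\log n .
\]
Here we used $(1+\e)^2(1-6\e)\le(1-\e)^2(1-2\e)$. By Lemma \ref{second}, \whp\
some vertex is unvisited.
\proofend

Corollary \ref{dig} is the case $\delta=1/d(n)$.

\section{Discussion and examples}\label{disc}

\subsection{Walks which attain the bounds}

Consider the non-backtracking walk on the complete graph, or the simple random
walk on the complete digraph. At each step, a given unvisited vertex is chosen
with probability at least $1/(n-1)$. After $(1+\e)n\log n$ steps, the expected
number of unvisited vertices is $O(n^{-\e})$. Thus the constant $1$ cannot be
improved in Theorem \ref{Th1}, Theorem \ref{Th2} or Corollary \ref{dig}.

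\subsection{Weakening the degree conditions?}

A third neighbour is needed in Lemmas \ref{turn} and \ref{flat}, to compare the
arcs at a vertex. Without it Theorem \ref{Th1} fails, since the non-backtracking
walk covers a cycle in $n-1$ steps.

Corollary \ref{dig} fails for each fixed out-degree $d\ge2$. Arrange $n/d$ layers
of $d$ vertices in a cycle, and direct an edge from each vertex to every vertex
of the next layer. A lap takes $n/d$ steps and visits a given vertex with
probability $1/d$, independently of other laps. After $r$ laps, the expected
number of unvisited vertices is at most $n(1-1/d)^r$. Hence \whp
\[
\Tc\le\frac{1+o(1)}{d\log(d/(d-1))}\;n\log n ,
\]
and $d\log(d/(d-1))>1$. Corollary \ref{dig} shows that the best constant for
minimum out-degree $d$ tends to $1$ as $d\to\infty$. We do not determine its
value for fixed $d$.

\end{document}
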